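\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\AAA}{\mathsf{A}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\title{McKay graphs and products of characters for alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

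\begin{abstract}
Let $\alpha$ be a nontrivial irreducible character of $G=\AAA_n$. Liebeck, Shalev and Tiep showed that the McKay graph $\MC(G,\alpha)$ has diameter $O(\log|G|/\log\alpha(1))$. We prove that the diameter is at most $(2+\eps)\log|G|/\log\alpha(1)+O_\eps(1)$, and that the constant $2$ is best possible. The bound extends to products of different irreducible characters. In particular we prove Gill's conjecture on such products for alternating groups. Together with work of Larsen and Tiep, this settles it for all non-abelian finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a character of a finite group $G$. The \emph{McKay graph} $\MC(G,\alpha)$ has a vertex for each $\chi\in\Irr(G)$, and an arrow from $\chi$ to each irreducible constituent of $\alpha\chi$. We say that a character or module \emph{covers} $G$ if every irreducible character occurs in it. Covering is preserved under multiplication by any character, so $\diam\MC(G,\alpha)\le l$ whenever $\alpha^l$ covers $G$.

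Liebeck, Shalev and Tiep \cite{LST1} conjectured that $\diam\MC(G,\alpha)\le C\log|G|/\log\alpha(1)$ for all non-abelian simple groups $G$ and nontrivial $\alpha\in\Irr(G)$. Sellke \cite{Se1} proved the analogue for symmetric groups. The alternating case was deduced from this in \cite[Theorem 2]{LST2}, and Larsen and Tiep \cite{LT} dealt with the groups of Lie type. These results determine the diameter up to a constant factor. Our first theorem finds the best leading constant for alternating groups.

\begin{theorem}\label{diam}
Let $G=\AAA_n$ with $n\ge5$.
\begin{enumerate}[\rm(i)]
\item For every $\eps>0$ there is $K(\eps)$, independent of $n$, such that every nontrivial $\alpha\in\Irr(G)$ satisfies
\[
\diam\MC(G,\alpha)\le(2+\eps)\frac{\log|G|}{\log\alpha(1)}+K(\eps).
\]
\item For every $c<2$ and all large $n$ there is a nontrivial $\alpha\in\Irr(G)$ of degree $n^{O_c(1)}$ with $\diam\MC(G,\alpha)\ge c\log|G|/\log\alpha(1)$. Thus the constant $2$ in {\rm(i)} cannot be lowered.
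\end{enumerate}
\end{theorem}

Part (i) is a special case of a result on products of different characters. Gill \cite{G} conjectured that a product of irreducible characters covers a simple group $G$ as soon as its degree exceeds a fixed power of $|G|$. This was proved for linear and unitary groups over large fields in \cite[Theorem 3]{LST2}, and for all simple groups of Lie type in \cite[\S8.2]{LT}. For symmetric and alternating groups, the results of \cite{Se1} and \cite[\S5.3]{LST2} require the factors to come in equal or similar pairs. We remove this requirement.

\begin{theorem}\label{gill}
There is an absolute constant $C$ with the following property. Let $G$ be a non-abelian finite simple group, or $\SSS_n$ with $n\ge5$. If $\chi_1,\dots,\chi_l\in\Irr(G)$ and $\prod_i\chi_i(1)\ge|G|^C$, then $\chi_1\cdots\chi_l$ covers $G$.
\end{theorem}

The new cases are $\AAA_n$ and $\SSS_n$. For these we obtain the following sharper form. Its exponent $2$ is optimal, by Theorem \ref{diam}(ii).

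\begin{theorem}\label{sharp}
For every $\eps>0$ there are $\delta,K>0$ with the following property. Let $G=\AAA_n$ or $\SSS_n$ with $n\ge5$, and let $\chi_1,\dots,\chi_l\in\Irr(G)$. Then $\chi_1\cdots\chi_l$ covers $G$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item $\prod_i\chi_i(1)\ge|G|^{2+\eps}$, and $\chi_i(1)\le|G|^\delta$ for all $i$;
\item $\prod_i\chi_i(1)\ge|G|^{2+\eps}\max_i\chi_i(1)^K$.
\end{enumerate}
\end{theorem}

Conjecture 4 of \cite{LST2} predicts that, for some constant $C$, any $Cn$ nontrivial irreducible characters of $\AAA_n$ have a product which covers $\AAA_n$. This follows from Theorem \ref{gill}, and for large $n$ we can say more.

\begin{corollary}\label{linear}
Let $G=\AAA_n$ or $\SSS_n$, with $n$ sufficiently large. Then every product of $n-1$ non-linear irreducible characters covers $G$.
\end{corollary}

For powers of a single character of $\SSS_n$, $n\geq 5$, this is due to Miller \cite{Mi}, who also showed that $n-1$ is best possible.

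We have not computed $C$ or $K$. Nor have we been able to remove the bound on the individual degrees in Theorem \ref{sharp}(i), so we leave the following open.

\begin{conj}
Let $\eps>0$, and let $G=\AAA_n$ or $\SSS_n$ with $n$ large in terms of $\eps$. Then every product of irreducible characters of total degree at least $|G|^{2+\eps}$ covers $G$.
\end{conj}

Section \ref{prel} collects estimates for degrees and character values. In Section \ref{approx} we compare a product of irreducible modules with a product of monomial modules, and show that it comes within $o(n)$ boxes of every Young diagram. Theorem \ref{gill} is deduced in Section \ref{pfgill}. In Section \ref{pfsharp} we remove the error of $o(n)$ boxes at negligible cost, proving Theorem \ref{sharp}. Section \ref{pfdiam} proves Theorem \ref{diam} and Corollary \ref{linear}.

\section{Some character theory for symmetric and alternating groups}\label{prel}

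Unless stated otherwise, $G=G_n$ is $\SSS_n$ or $\AAA_n$, and $G_m$ is the pointwise stabilizer in $G$ of $n-m$ points. Asymptotic statements refer to sequences of examples with $n\to\infty$. Error terms are uniform over group elements and over the members of a list.

Write $V_\la$, $\chi^\la$, $f^\la$ for the irreducible module, character and degree labelled by $\la\vdash n$, and $\la'$ for the conjugate partition. A \emph{shape} of $\chi\in\Irr(G)$ is a partition $\la$ such that $\chi$ occurs in $\chi^\la|_G$. A \emph{line} of a diagram is a row or a column. We write $U\succeq U'$ if each irreducible constituent of $U'$ occurs in $U$. The module induced from the outer tensor product $U\boxtimes U'$ of two symmetric group modules is denoted by $U\circ U'$. Finally, $\tau^k$ is the $k$th tensor power of the natural permutation module $\tau$.

\subsection{Reductions and degree estimates}

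We use the following standard facts; see \cite{JK}, and \cite{BR} for (F4).

\begin{enumerate}
\item[(F1)] If $\chi^\la$ splits on $\AAA_n$, its two constituents are interchanged by every odd permutation, and so agree on $\AAA_{n-2}$. Hence, if $\chi_i$ has shape $\la^i$, then $\prod\chi_i$ and $\bigotimes V_{\la^i}$ have the same constituents on $G_{n-2}$. In particular, if $m\le n-2$ and $V_\rho$ occurs in $\bigotimes V_{\la^i}|_{\SSS_m}$, then some constituent of $\prod\chi_i$ has a shape containing $\rho$.

\item[(F2)] $V_\mu$ occurs in $V_\la\otimes\tau^k$ if and only if the \emph{distance} $|\la\setminus\mu|$ is at most $k$. For $k\le n$, the modules $\tau^k$ and $\Ind_{\SSS_{n-k}}^{\SSS_n}1$ have the same constituents.

\item[(F3)] If $V_\mu$ occurs in $V_\alpha\circ V_\beta$, then $\mu$ contains $\alpha$ and $\beta$, and $f^\mu\ge f^\alpha f^\beta$. Moreover $\mu_{i+j-1}\le\alpha_i+\beta_j$, and likewise for the conjugates.

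\item[(F4)] Let $E_d=(\C^{d|d})^{\otimes n}$, of dimension $(2d)^n$, with the signed permutation action of $\SSS_n$. Its constituents are the $V_\la$ of Durfee size at most $d$, and $E_d\otimes E_{d'}\cong E_{2dd'}$. Its irreducible summands are indexed by certain chains of $2d$ diagrams of Durfee size at most $d$, so there are at most $(n+1)^{4d^2}$ of them. By restricting $E_d$ to a Young subgroup, we see that a $\circ$-product of irreducibles of Durfee size at most $d$ has a constituent of Durfee size at most $d$.

\item[(F5)] If every line of $\la\vdash n$ has length at most $L$, then $f^\la\ge(n/2eL)^n$, by the hook formula.
\end{enumerate}

For a list $\mathbf x$ of non-negative reals with sum $|\mathbf x|$, set $\Ent(\mathbf x)=\sum_{x\in\mathbf x}x\log(|\mathbf x|/x)$. This function is homogeneous of degree $1$ and non-decreasing in each entry. For a list of $u$ integers, the logarithm of the corresponding multinomial coefficient lies between $\Ent(\mathbf x)-u\log(|\mathbf x|+1)$ and $\Ent(\mathbf x)$.

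The boxes of $\la$ which lie in no line of length greater than $L$ form a translate of a diagram $\beta(\la,L)\subseteq\la$. Let $b(\la,L)$ be the number of these boxes.

\begin{lem}\label{deg}
Let $\la\vdash n$, $\beta=\beta(\la,L)$ and $b=b(\la,L)$.
\begin{enumerate}[\rm(i)]
\item If $\mathbf x$ lists the lengths of the lines longer than $L$, then $\log f^\la\le\log\binom nb+\log f^\beta+\Ent(\mathbf x)$.
\item If $n$ is large and $1\le L\le n/10$, then $b\log(n/3L)\le2\log f^\la$.
\item The sum of $x\log(2en/x)$ over the lines of length $x\in[n^{2/3},n/10]$ is $O(\log f^\la)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A standard tableau is determined by its restriction to $\beta$, the set of entries in each row longer than $L$, and the set of remaining entries in each column longer than $L$.

(ii), (iii) Let $r$ be the Durfee size of $\la$. Larsen and Shalev \cite[Theorem 2.2]{LS} proved that, uniformly in $\la$,
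\[
D(\la):=\frac{(n-1)!}{\prod_{i\le r}(\la_i-i)!\,(\la'_i-i)!}\le(f^\la)^{1+o(1)}.
\]
Here $D(\la)$ is the multinomial coefficient whose parts are the $\la_i-i$, the $\la_i'-i$, and $r-1$ ones. Hence $D(\la)\ge\prod_h(n/3h)^h$, where $h$ runs over any subcollection of the positive parts. The parts of size at most $L$ have sum at least $\min(b,n-1)$, which gives (ii). A line of length $x\ge n^{2/3}$ yields a part in $[x/2,x]$, which gives (iii).
\end{proof}

\subsection{Some character estimates}

Let $|g|$ be the least number of transpositions with product $g$. F\'eray and \'Sniady \cite[Theorem 1]{FS} proved that there is an absolute constant $a$ such that
\begin{equation}\label{fs}
|\chi^\la(g)|/f^\la\le\bigl(a\max(\la_1,\la_1',|g|)/n\bigr)^{|g|}\qquad(\la\vdash n,\ g\in\SSS_n).
\end{equation}
By \cite[Theorem 1.1]{LS} we also have, uniformly as $s\to\infty$,
\begin{equation}\label{ls}
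|\chi^\mu(g)|\le(f^\mu)^{1/2+o(1)}\qquad(\mu\vdash s,\ g\in\SSS_s\text{ without fixed points}).
\end{equation}

For fixed $w>0$, call $\la\vdash n$ \emph{$w$-flat} if its lines have length at most $n^{1-w+o(1)}$.

\begin{prop}\label{flat}
Fix $0<w\le1/4$ and an integer $t>2/w$. If $\chi_1,\dots,\chi_t\in\Irr(G)$ have $w$-flat shapes, then $\chi_1\cdots\chi_t$ covers $G$ for large $n$.
\end{prop}

\begin{proof}
We claim that if $\chi$ has a $w$-flat shape $\la$ and $g\in G$ moves exactly $s$ points, then
\begin{equation}\label{ratio}
|\chi(g)|/\chi(1)\le n^{-(w-o(1))s/2}.
\end{equation}
At most $n^s$ elements move exactly $s$ points, so the claim gives $\sum_{g\ne1}\prod_i|\chi_i(g)/\chi_i(1)|<1$. The identity term then dominates the inner product of $\prod\chi_i$ with any irreducible character, and the result follows.

First take $\chi=\chi^\la$. For $s\le n^{3/4}$ the claim follows from \eqref{fs}, since $s/2\le|g|\le s$. Let $s>n^{3/4}$, and put $k=\lfloor\sqrt n\rfloor$ and $q=\lfloor(1-1/\log n)s/k\rfloor$. If $\kappa\subseteq\la$ has size at least $n/\log n$, then \eqref{fs} gives $|\chi^\kappa(y)|\le f^\kappa z^{|y|}$ for $y\in\SSS_k$, where $z=n^{-w+o(1)}$. Now $\sum_yz^{2|y|}=\prod_{i<k}(1+iz^2)$, and $k$ has at most $2^k$ partitions. By Cauchy--Schwarz, the number of irreducible summands of $V_\kappa|_{\SSS_k}$ is therefore at most
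\[
2^kf^\kappa\bigl((1+kz^2)^k/k!\bigr)^{1/2}\le f^\kappa n^{-(w-o(1))k}.
\]
This number is the total dimension of the multiplicity spaces, which are $\SSS_{|\kappa|-k}$-modules with shapes inside $\kappa$. So we may iterate, and $V_\la$ has at most $f^\la n^{-(w-o(1))kq}$ irreducible summands over $\SSS_k^q\le\SSS_s$. Writing $V_\la|_{\SSS_s}=\bigoplus m_\mu V_\mu$, we obtain $\sum m_\mu\le f^\la n^{-(w-o(1))s}$. By \eqref{ls} and H\"older's inequality, there is $\sigma=1/2+o(1)$ with
\[
|\chi^\la(g)|\le\sum m_\mu(f^\mu)^\sigma\le(f^\la)^\sigma\Bigl(\sum m_\mu\Bigr)^{1-\sigma}.
\]
This proves \eqref{ratio} for $\chi^\la$.

If $\chi^\la$ splits on $G$, then $\chi(g)=\chi^\la(g)/2$ unless the cycles of $g$ have distinct odd lengths. In that case the centralizer of $g$ has order at most $n^{\sqrt n}$, whereas $\chi(1)\ge n^{(w-o(1))n}$ by (F5). So \eqref{ratio} holds again.
\end{proof}

Flat constituents can be detected through moments of Jucys--Murphy elements, in the manner of Biane \cite{Bi}.

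\begin{lem}\label{moment}
Fix $0<w\le1/4$. Let $U$ be an $\SSS_n$-module whose character $\psi$ satisfies $|\psi(g)|/\psi(1)\le n^{-w|g|+o(1)}$ whenever $|g|$ is bounded. Then $w$-flat constituents account for a proportion $1-o(1)$ of $\dim U$.
\end{lem}

\begin{proof}
Fix $p\ge1$ and put $J_k=\sum_{i<k}(i\,k)$. The element $Z=\sum_kJ_k^{2p}$ acts on $V_\la$ as the scalar $\sum_{(i,j)\in\la}(j-i)^{2p}$, which is at least $(\max(\la_1,\la_1')-1)^{2p}$.

In the expansion of $J_k^{2p}$ there are $O_p(n^v)$ words involving exactly $v$ distinct transpositions. The first occurrence of each of these raises $|\cdot|$ by one, and every other letter lowers it by at most one. So the product $g$ of such a word has $|g|\ge2v-2p$. It follows that $\psi(Z)/\psi(1)\le n^{1+2p(1-w)+o(1)}$. By Markov's inequality, shapes with a line longer than $1+n^{1-w+1/p}$ account for a proportion $o(1)$. Now let $p\to\infty$ slowly.
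\end{proof}

\section{Approximate covering}\label{approx}

A list $\la^1,\dots,\la^l\vdash n$ is a \emph{small family of weight $W$}, for a constant $W>0$, if
\[
\max_i\log f^{\la^i}=o(n\log n)\quad\text{and}\quad\sum_i\log f^{\la^i}=(W+o(1))n\log n.
\]
The family is \emph{diffuse} if $\sum_ib(\la^i,n^{1-c})=o(n)$ for each fixed $c>0$. The aim of this section is the following result.

\begin{prop}\label{near}
Let $V=\bigotimes V_{\la^i}$, where the $\la^i$ form a small family of weight $W$.
\begin{enumerate}[\rm(i)]
\item If $W>2$, then $V|_{\SSS_N}\otimes\tau^k$ covers $\SSS_N$ for some $N=n-o(n)$ and $k=o(n)$.
\item If the family is diffuse and $W\le1/4$, then the shape of some constituent of $V$ contains a $W$-flat diagram of size $n-o(n)$.
\end{enumerate}
\end{prop}

\subsection{Standard modules}

A \emph{standard module} $P$ is a $\circ$-product of modules of the form $V_\alpha$ or $\sgn\otimes V_\alpha$. The partitions $\alpha$ are its \emph{pieces}. Replacing each $V_\alpha$ by the Young permutation module $M^\alpha$ gives a monomial module $M(P)$ containing $P$. Let $\Ent(P)$ be the value of $\Ent$ on the list of row lengths of all the pieces, so that $\Ent(P)\ge\log\dim P$. Writing $\ell(\alpha)$ for the number of rows of $\alpha$, put
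\[
\err(P)=\sum_{\text{pieces }\alpha}\ell(\alpha)\sqrt{|\alpha|-\alpha_1}.
\]

\begin{lem}\label{model}
Let $V$ be as in Proposition \ref{near}. There are $N=n-o(n)$, $k=o(n)$ and standard $\SSS_N$-modules $P_1,\dots,P_q$ such that:
\begin{enumerate}[\rm(a)]
\item $V|_{\SSS_N}\otimes\tau^k\succeq\bigotimes P_i$;
\item $\sum\err(P_i)=o(n)$;
\item $\sum\Ent(P_i)\ge(W-o(1))n\log n$, and $\max\Ent(P_i)=o(n\log n)$;
\item if the family is diffuse and $c>0$ is fixed, then the rows of length at most $n^{1-c}$, in all pieces of all the $P_i$, have total length $o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) \emph{Choice of scales.} By Lemma \ref{deg}(iii), the sum of $x\log(2en/x)$ over the lines of length $x\in[n^{2/3},n/10]$ in all the $\la^i$ is $O(n\log n)$. For $\gamma=2^{-5^j}$ with $t\le j<2t$, the intervals $(n^{1-\gamma},n^{1-\gamma^5}]$ are disjoint, so one of them contributes $O(n\log n/t)$. Letting $t\to\infty$ slowly enough, we find $\gamma\to0$ such that
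\begin{equation}\label{gap}
\sum_{n^{1-\gamma}<x\le n^{1-\gamma^5}}x\log(2en/x)=o(n\log n),
\end{equation}
the sum being over lines of the $\la^i$. We may also arrange that $\gamma\ge1/\log\log n$, that $\max\log f^{\la^i}=o(\gamma^7n\log n)$, and, in the diffuse case, that $\sum b(\la^i,n^{1-\gamma})=o(n)$. Set
\[
L=\lfloor n^{1-\gamma}\rfloor,\quad N=\lfloor(1-\gamma)n\rfloor,\quad T=\gamma^{-3},\quad u=\lceil n^{\gamma^5}\rceil,\quad d=(2u)^T.
\]
Then $\log d=O(\gamma^2\log n)$.

Call a line \emph{long} if its length exceeds $n^{1-\gamma^5}$. Each $\la^i$ has at most $u$ long rows and at most $u$ long columns; let $\mathbf x^i$ list their lengths. Put $\beta^i=\beta(\la^i,L)$ and $b_i=|\beta^i|$. Lemma \ref{deg}(ii) gives
\begin{equation}\label{sizes}
\sum b_i=O(n/\gamma),\qquad b_i=o(\gamma^6n),\qquad b(\la^i,n^{1-\gamma^5})=o(\gamma^2n).
\end{equation}
Deleting entries from a list of sum at most $2n$ lowers $\Ent$ by at most the sum of $x\log(2en/x)$ over the deleted entries. So Lemma \ref{deg}(i) and \eqref{gap} give
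\begin{equation}\label{budget}
\sum_i\Bigl(\log\tbinom n{b_i}+\log f^{\beta^i}+\Ent(\mathbf x^i)\Bigr)\ge(W-o(1))n\log n.
\end{equation}

Order the $\la^i$ by decreasing $b_i$, and divide them into consecutive batches of $T$, the last possibly shorter. Each batch will yield one standard module.

Every $\la^i$ has a long line, by \eqref{sizes}. Call a batch \emph{exceptional} if some member has two long lines. Such a member contains $(x,x)$, $(2^x)$ or $(x,1^{x-1})$ with $x>n^{1-\gamma^5}$, and so has degree at least $2^{x-1}$. Hence there are at most $n^{o(1)}$ exceptional batches.

\smallskip
(ii) \emph{Induced modules in a restriction.} Consider a batch, indexed by $j$, and put $b=\sum_jb_j=o(\gamma^3n)$. Let $\la=\la^j$ and $\beta=\beta^j$. For $x\in\mathbf x^j$ we have $\lfloor(1-2\gamma)x\rfloor\le x-L$. By \eqref{sizes},
\[
\sum_{x\in\mathbf x^j}\lfloor(1-2\gamma)x\rfloor\le(1-2\gamma)(n+u^2)\le N-b,\qquad \sum_{x\in\mathbf x^j}(x-L)\ge N.
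\]
We can therefore shorten each long line to a length between $\lfloor(1-2\gamma)x\rfloor$ and $x-L$, so that the new row lengths form a partition $\alpha$, the new column lengths form a partition $\tilde\alpha$, and $|\alpha|+|\tilde\alpha|=N-b_j$. Put $K_j^+=V_\alpha\circ(\sgn\otimes V_{\tilde\alpha})$. Shortening further within the same limits, to total size $N-b$, gives in the same way a submodule $K_j$ of $K_j^+|_{\SSS_{N-b}}$. We claim that
\begin{equation}\label{restr}
V_\la|_{\SSS_N}\succeq K_j^+\circ V_\beta.
\end{equation}

Suppose that $\la$ has $a$ rows and $a'$ columns longer than $L$. Then $a'+\beta_1\le L$. By (F3), any constituent $V_\mu$ of the right-hand side of \eqref{restr} satisfies $\mu_i\le\alpha_i+a'+\beta_1\le\la_i$ for $i\le a$. Similarly $\mu_i'\le\la_i'$ for $i\le a'$, and $\mu_{a+i}\le a'+\beta_i$ for all $i$. Thus $\mu\subseteq\la$, proving the claim.

\smallskip
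(iii) \emph{Merging a batch.} The formula $f^\alpha=|\alpha|!\prod_{i<i'}(l_i-l_{i'})/\prod_il_i!$, where $l_i=\alpha_i+u-i$ for $1\le i\le u$, shows that
\[
\log\dim K_j\ge(1-3\gamma)\Ent(\mathbf x^j)-O(u^2\log n).
\]
Each $K_j$ embeds in $E_u$, so $\bigotimes K_j$ embeds in $E_d$. By (F4) it has a constituent $V_\theta$ of Durfee size at most $d$ with
\begin{equation}\label{theta}
\log f^\theta\ge(1-3\gamma)\sum_j\Ent(\mathbf x^j)-n^{o(1)}.
\end{equation}
If the batch is not exceptional, then $f^\theta=1$ and every $\Ent(\mathbf x^j)$ is zero, so the error term can be omitted.

Tensor the modules $K_j^+\circ V_{\beta^j}$, and take the Mackey summand in which the sets of sizes $b_j$ are disjoint. It is induced from $Y=\SSS_{N-b}\times\prod_j\SSS_{b_j}$. Regard $K_j^+$ as a $Y$-module on which $\SSS_{b_j}$ acts trivially. Then $\bigotimes K_j^+$ has a constituent $V_\theta\boxtimes(\boxtimes_jV_{\sigma^j})$. Each $V_{\sigma^j}$ occurs in $E_d$, so $f^{\sigma^j}\le(2d)^{b_j}$.

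Choose a constituent $V_{\rho^j}$ of $V_{\sigma^j}\otimes V_{\beta^j}$. Then $V_{\beta^j}$ occurs in $V_{\sigma^j}\otimes V_{\rho^j}$, so $f^{\rho^j}\ge f^{\beta^j}(2d)^{-b_j}$. By (F4), the $\circ$-product of the $V_{\rho^j}$ has a constituent $V_\varphi$ of Durfee size at most $r:=\max_j\sqrt{b_j}$. We have shown that
\[
\bigotimes_jV_{\la^j}|_{\SSS_N}\succeq V_\theta\circ V_\varphi.
\]
Using (F3), $\binom Nb\ge(N/b)^b$ and $\sum b_j\log(b/b_j)\le b\log T$, we also get
\begin{equation}\label{phi}
\log\tbinom Nb+\log f^\varphi\ge\sum_j\Bigl(\log\tbinom n{b_j}+\log f^{\beta^j}\Bigr)-b\log(4eTd).
\end{equation}
By \eqref{sizes}, the error terms in \eqref{phi} sum to $O(\gamma n\log n)$ over all batches.

\smallskip
(iv) \emph{Separating rows from columns.} Let $\varphi^+$ consist of the rows of $\varphi$ which meet the diagonal, and let $\varphi^-$ be the conjugate of the partition formed by the other rows. Both have at most $r$ rows. The module $V_{\varphi^+}\circ(\sgn\otimes V_{\varphi^-})$ contains $V_\varphi$. All its shapes contain both $\varphi^+$ and $(\varphi^-)'$, and so lie within distance $r^2$ of $\varphi$.

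In an exceptional batch, split $\theta$ in the same way, at a cost of distance at most $d^2$. In any other batch $V_\theta$ is trivial or the sign module, and we use a single piece with one row. The resulting pieces define the standard module $P$ of the batch.

By the ordering of the $b_i$, the sum of $r^2$ over all batches is at most $\max b_i+\sum b_i/T=O(\gamma^2n)$. Hence (a) follows from (F2). By Cauchy--Schwarz,
\[
\sum\err(P)\le2\Bigl(\sum r^2\Bigr)^{1/2}\Bigl(\sum b_i\Bigr)^{1/2}+n^{1/2+o(1)}=O(\sqrt\gamma\,n),
\]
which is (b). As $P$ contains $V_\theta\circ V_\varphi$, the first part of (c) follows from \eqref{budget}, \eqref{theta} and \eqref{phi}. The second holds because $\Ent(P)\le N\log(4d)+b\log N$.

For (d), the pieces coming from the partitions $\varphi$ have total size $\sum b_i=o(n)$. Any other row of length at most $n^{1-c}$ belongs to an exceptional batch, and there are only $n^{o(1)}$ such rows.
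\end{proof}

\subsection{Colourings}

Let $P$ be a standard $\SSS_N$-module. Up to signs, $\SSS_N$ permutes an orthonormal basis of $M(P)$ indexed by \emph{colourings} of the $N$ points. There is one colour for each row of each piece, and it is used as many times as the length of that row. Given several colourings, the classes of their common refinement are called \emph{cells}.

The next lemma transfers information from $M(P)$ back to $P$. The use of content sums and dominance in its proof is adapted from O'Donnell and Wright \cite{OW}.

\begin{lem}\label{transfer}
Let $P_1,\dots,P_q$ be standard $\SSS_N$-modules. Put $M=\bigotimes M(P_i)$ and $E=\sum\err(P_i)$.
\begin{enumerate}[\rm(i)]
\item Suppose that colourings for the $P_i$ can be chosen so that all but $k$ points lie in cells of size one. Then $\bigotimes P_i\otimes\tau^{k+\lfloor E\rfloor}$ covers $\SSS_N$.
\item For $t\ge1$, the constituents of $\bigotimes P_i\otimes\tau^{\lfloor tE\rfloor}$ account for a proportion at least $1-1/t$ of $\dim M$.
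\end{enumerate}
\end{lem}

\begin{proof}
Decompose each $M^\alpha$ into isotypic components. This splits $M$ into orthogonal submodules, indexed by a choice of partition $\hat\alpha$ dominating $\alpha$ for each piece $\alpha$ of each $P_i$. Put $D=\sum_\alpha|\alpha\setminus\hat\alpha|$. By (F2), all constituents of the corresponding submodule occur in $\bigotimes P_i\otimes\tau^D$.

Put $n(\alpha)=\sum_a(a-1)\alpha_a$ and $c(\alpha)=\sum_a\binom{\alpha_a}2-n(\alpha)$. The sum of the transpositions acting on $M^\alpha$ induces a self-adjoint operator $C_\alpha$ on $M$, which acts on the above submodule as $c(\hat\alpha)$. Let $\Delta=\hat\alpha-\alpha$, a vector of length $\ell(\alpha)$. Dominance and summation by parts give
\[
c(\hat\alpha)-c(\alpha)=\tfrac12\|\Delta\|_2^2+\sum_a\Delta_a(\alpha_a-a+\tfrac12)\ge\tfrac12\|\Delta\|_2^2.
\]
Suppose that a probability distribution on the submodules satisfies
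\begin{equation}\label{content}
\mathbb E\,c(\hat\alpha)\le\sum_a\tbinom{\alpha_a}2+n(\alpha)\qquad\text{for every piece }\alpha.
\end{equation}
Then $\mathbb E\|\Delta\|_2^2\le4n(\alpha)$, and so
\[
\mathbb E|\alpha\setminus\hat\alpha|=\tfrac12\mathbb E\|\Delta\|_1\le\sqrt{\ell(\alpha)n(\alpha)}\le\ell(\alpha)\sqrt{|\alpha|-\alpha_1}.
\]
Thus $\mathbb ED\le E$.

In the basis of colourings, every diagonal entry of $C_\alpha$ equals $\sum_a\binom{\alpha_a}2$. Its other nonzero entries are $\pm1$, and correspond to interchanging two different colours of $\alpha$ at two points. Hence \eqref{content} holds when the submodules are weighted by dimension, and Markov's inequality gives (ii).

For (i), add one more colouring, which gives each of the $k$ exceptional points its own colour and all other points a common colour. Tensor $M$ with the corresponding permutation module $M_0$, noting that $\tau^k\succeq M_0$. All cells now have size one, so the orbit of our basis vector spans a regular submodule $R$ of $M\otimes M_0$.

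An interchange of colours of $\alpha$ at points $x,y$ stays in this orbit only if $x$ and $y$ agree in all the other colourings. Given $x$, such a point $y$ is determined by its colour in $\alpha$. If $x$ has the $a$th colour, at most $a-1$ such points $y$ have an earlier colour. So there are at most $n(\alpha)$ such interchanges, and the compression of $C_\alpha$ to $R$ is at most $\sum_a\binom{\alpha_a}2+n(\alpha)$.

Given $\nu\vdash N$, take a unit vector in the $V_\nu$-isotypic component of $R$. The squared norms of its projections to our submodules, tensored with $M_0$, form a distribution satisfying \eqref{content}. So some projection with $D\le E$ is nonzero, and (i) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{near}]
Take $N$ and the $P_i$ from Lemma \ref{model}. For a colouring $c$ and a point $x$ whose colour class has size $h$, put $Y_c(x)=\log(N/h)/\log N\in[0,1]$. Let $w(c)$ be the average of $Y_c$. For colourings $c_i$ belonging to the $P_i$, Lemma \ref{model}(c) says that $\sum w(c_i)\ge W-o(1)$ and $\max w(c_i)=o(1)$.

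Suppose that the $c_i$, for $i$ in some set $I$, are chosen uniformly and independently. Fix a point $x$, and put $X=\sum_{i\in I}Y_{c_i}(x)$. Conditionally on the colours of $x$,
\begin{equation}\label{cell}
\text{the cell of $x$ has expected size at most }1+N^{1-X}.
\end{equation}

(i) Fix $t$ and $\eps>0$ with $t(1-e^{-W/t})>2+3\eps$. Choose $t$ disjoint sets $I$, each with $\sum_Iw(c_i)=W/t+o(1)$. For each $I$, \eqref{cell} and Jensen's inequality show that the common refinement $c$ satisfies
\[
\mathbb E\,w(c)\ge\mathbb E\min(X,1)-o(1)\ge1-\prod_{i\in I}(1-w(c_i))-o(1)\ge1-e^{-W/t}-o(1).
\]
We thus obtain refinements $c^1,\dots,c^t$ with $\sum w(c^j)\ge2+2\eps$. We remain free to permute the points separately in each $c^j$.

Do this so as to minimize $\sum_xS(x)^2$, where $S=\sum_jY_{c^j}$. If $S(x)-S(y)>1$, then $0<Y_{c^j}(x)-Y_{c^j}(y)\le1$ for some $j$, and interchanging $x$ and $y$ in $c^j$ lowers the sum. So the values of $S$ differ by at most $1$, and $S(x)\ge1+2\eps$ for every $x$.

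For each $j$, divide $[0,1]$ into boundedly many intervals of length at most $\eps/t$, and call their preimages under $Y_{c^j}$ \emph{layers}. For all but $o(N)$ points $x$, each of the $t$ layers containing $x$ has size at least $N/\log N$. Now permute each $c^j$ uniformly within its layers, independently for different $j$. The probability that such a point $x$ shares a cell with a given $y\ne x$ is at most
\[
\prod_j\bigl(N^{-Y_{c^j}(x)+\eps/t}\log N\bigr)\le N^{-1-\eps}(\log N)^t,
\]
where $Y_{c^j}$ is evaluated before permuting. So for some choice, all but $o(N)$ points lie in cells of size one. Now apply Lemma \ref{transfer}(i) and Lemma \ref{model}(a),(b).

(ii) Let $I$ consist of all the indices, and fix $\eps>0$. By Lemma \ref{model}(d), deleting from $X$ the summands exceeding $\eps$ changes its mean by $o(1)$. The remaining sum has variance at most $\eps$ times its mean. As $\eps$ is arbitrary, Chebyshev's inequality gives $X\ge W-o(1)$ with probability $1-o(1)$. By \eqref{cell}, almost every tuple of colourings has all but $o(n)$ points in cells of size at most $n^{1-W+o(1)}$.

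The orbit of such a tuple spans a submodule $M'\circ M''$ of $M=\bigotimes M(P_i)$, where $M'$ is the monomial module belonging to these small cells. The absolute value of the character ratio of $M'$ at $g$ is at most the probability that $g$ preserves a random colouring with these cell sizes. For bounded $|g|$ this is at most $n^{-W|g|+o(1)}$. By Lemma \ref{moment} and (F3), shapes containing a $W$-flat diagram of size $n-o(n)$ account for a proportion $1-o(1)$ of $\dim M$.

By Lemma \ref{transfer}(ii) with $t=2$, one such shape lies within distance $o(n)$ of a shape $\mu$ occurring in $V|_{\SSS_N}$. The intersection of its flat subdiagram with $\mu$ is the required diagram.
\end{proof}

\section{Gill's conjecture: Proof of Theorem \ref{gill}}\label{pfgill}

For simple groups of Lie type, the assertion is proved in \cite[\S8.2]{LT}. In any single group under consideration, each non-linear $\chi\in\Irr(G)$ has $|\chi(g)|<\chi(1)$ for $g\ne1$, so all sufficiently long products of such characters cover $G$. We may therefore assume that $G=\AAA_n$ or $\SSS_n$ with $n$ large. Let $\la^i$ be a shape of $\chi_i$.

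\smallskip
(i) There is $0<\delta\le1/3$ such that the following holds for large $n$. If a list of partitions has degrees at most $(n!)^\delta$, and the product of the degrees lies between $(n!)^3$ and $(n!)^4$, then the tensor product has a constituent of degree at least $(n!)^{1/3}$.

Indeed, otherwise we obtain a small family of weight at least $3$ with no such constituent. Apply Proposition \ref{near}(i) to a target with lines of length $O(\sqrt n)$. Some constituent then has a subdiagram of size $n-o(n)$ with lines of length $O(\sqrt n)$. By (F5) its degree is at least $(n!)^{1/2-o(1)}$, a contradiction.

Consequently, by taking $C$ large, we can find any prescribed number of disjoint sublists of the $\la^i$, each of whose tensor products has a constituent $V_\mu$ with $f^\mu\ge(n!)^\delta$. (A factor of degree greater than $(n!)^\delta$ is such a sublist by itself.) Put $L=n^{1-\delta/2}$. Lemma \ref{deg}(i) gives
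\[
\log f^\mu\le b(\mu,L)\log n+(\delta/2+o(1))n\log n.
\]
So $\mu$ contains the $(\delta/2)$-flat diagram $\beta(\mu,L)$, of size at least $\delta n/3$.

\smallskip
(ii) Fix an integer $t>4/\delta$. Divide $n-2$ of the points into nearly equal blocks $B_1,\dots,B_t$, and put $Y=\prod\SSS_{B_j}$. Given $j$, each $V_\mu$ from (i) has a $Y$-constituent whose $j$th component is $(\delta/2)$-flat. By Proposition \ref{flat}, the product of $t$ such constituents is an outer tensor product whose $j$th component covers $\SSS_{B_j}$. Doing this for each $j$, we see that the product of $t^2$ sublists covers $Y$.

In particular, this product has a $Y$-constituent all of whose components have lines of length $O(\sqrt n)$. By (F3) and (F1), the corresponding product of the $\chi_i$ has a constituent with a $\frac14$-flat shape. By Proposition \ref{flat}, the product of nine such constituents covers $G$. So $9t^2$ sublists suffice. \qed

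\section{The optimal exponent: Proof of Theorem \ref{sharp}}\label{pfsharp}

\subsection{Induced modules in tensor products}

Sellke \cite{Se1,Se2} showed that a tensor product of two modules covers a group if the Plancherel measures of their sets of constituents have sum greater than $1$. We need a version of this relative to a subgroup.

\begin{lem}\label{relative}
Let $H\le G$ be arbitrary finite groups, and let $U_1,U_2$ be unitary $G$-modules. Let $\Pi_i$ be the orthogonal projection onto a nonzero $H$-submodule $X_i$ of $U_i$. Suppose that
\[
\sum_{gH\ne H}\Tr(\Pi_i\,g\Pi_ig^{-1})<\Tr\Pi_i\qquad(i=1,2).
\]
Then $U_1\otimes U_2\succeq\Ind_H^GX$ for some nonzero $H$-module $X$.
\end{lem}

\begin{proof}
Put $k=[G:H]$ and $S=\sum_{gH}g\Pi_ig^{-1}$. The rank of $S$ is at least $(\Tr S)^2/\Tr(S^2)>\frac k2\dim X_i$. So the kernel of the natural map $\Ind_H^GX_i\to U_i$ has less than half the dimension of its domain. Hence the constituents which do not occur in $U_i$ account for less than half of $\dim\Ind_H^GX_i$. The same is then true of some irreducible summand of $X_i$, and we replace $X_i$ by that summand.

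Let $Q_i$ be the projection of $\Ind_H^GX_i$ onto these missing constituents. By Schur's lemma, the compression of $Q_i$ to $X_i$ is a scalar, namely $q_i=\Tr Q_i/(k\dim X_i)<1/2$.

Put $X=X_1\otimes X_2$, and let $U$ be a constituent of $\Ind_H^GX$. There is an $H$-fixed unit vector $z\in X_1\otimes X_2\otimes U^*$. Then $Z=k^{-1/2}\sum_{gH}gz$ is a $G$-fixed unit vector in $\Ind_H^GX_1\otimes\Ind_H^GX_2\otimes U^*$. Distinct translates of $X_2$ are orthogonal, so $\|Q_1Z\|^2=\langle Q_1z,z\rangle=q_1$. Similarly $\|Q_2Z\|^2=q_2$. As $q_1+q_2<1$, the $G$-fixed vector $(1-Q_1)(1-Q_2)Z$ is nonzero. Hence $U$ occurs in $U_1\otimes U_2$.
\end{proof}

We return to $G=\AAA_n$ or $\SSS_n$.

\begin{lem}\label{square}
Fix $B\ge1$, and fix $\eta>0$ sufficiently small in terms of $B$. Let $h=\lfloor\sqrt{\eta n}\rfloor$, $m=h^2$ and $\Box=(h^h)$. Let $H$ be the stabilizer in $G$ of a set $A$ of $m$ points. Suppose that $\chi_1,\dots,\chi_{18}\in\Irr(G)$ have degree at most $n^{Bm}$, and have shapes containing $\Box$. Then, for large $n$, we have $\prod\chi_i\succeq\Ind_H^GX$ for some nonzero $X$.
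\end{lem}

\begin{proof}
For an $m$-set $A'$, let $\pi_{A'}\in\C\SSS_{A'}$ be the central idempotent belonging to $\Box$. It lies in $\C\AAA_n$, since $\Box$ is self-conjugate. Let $U\subseteq V_\la$ afford one of the $\chi_i$. By (F1), $\pi_AU\ne0$. Let $\Pi$ be the projection of $V_\la$ onto $\pi_AU$, and put $\omega(y)=\Tr(\Pi y)/\Tr\Pi$. This positive functional is invariant under conjugation by $H$. So $p_j:=\omega(\pi_{A'})$ depends only on $j=|A'\setminus A|$. We bound $p_j$ in two ways.

\smallskip
(i) Consider the sum of $\pi_{A''}$ over all $m$-subsets $A''$ of $A\cup A'$. It is central in $\C\SSS_{m+j}$. It vanishes on $V_\mu$ unless $\mu\supseteq\Box$, and otherwise acts as
\[
\binom{m+j}j\frac{f^\Box f^{\mu/\Box}}{f^\mu}=\frac{\HH_\mu}{\HH_\Box}\cdot\frac{f^{\mu/\Box}}{j!}.
\]
Here $\HH$ denotes the product of hook lengths, and $f^{\mu/\Box}$ counts standard skew tableaux.

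Let $\rho$, $\sigma$, $\xi$ be the parts of $\mu/\Box$ lying to the right of $\Box$, below it, and diagonally beyond it. Then $f^{\mu/\Box}/j!\le(\HH_\rho\HH_\sigma\HH_\xi)^{-1}$. By (F3), the diagram formed by $\rho$ and $\xi$ has hook product at most $2^j\HH_\rho\HH_\xi$, and similarly for $\sigma$ and $\xi$. So the hooks of $\mu$ outside $\Box$ have product at most $4^j\HH_\rho\HH_\sigma\HH_\xi$. Writing $h_{ab}$ for the hook lengths of $\Box$, our scalar is therefore at most
\[
4^j\prod_{a,b\le h}\Bigl(1+\frac{\rho_a+\sigma'_b}{h_{ab}}\Bigr).
\]

Now $\rho_a$ decreases with $a$, while $\sum_b1/h_{ab}$ increases, and $\sum_{a,b}1/h_{ab}\le2h$. Chebyshev's sum inequality gives $\sum_{a,b}\rho_a/h_{ab}\le2|\rho|$, and likewise for $\sigma$. So the scalar is at most $(4e^2)^j\le30^j$. Exactly $\binom mj$ of the sets $A''$ have $|A''\setminus A|=j$. Applying $\omega$, we obtain
\begin{equation}\label{p1}
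p_j\le30^j\big/\tbinom mj\le(30j/m)^j.
\end{equation}

\smallskip
(ii) Suppose that $j\ge4n^{3/4}$. For a $j$-set $J$, let $F_J$ be the projection of $V_\la$ onto the $\SSS_J$-constituents whose shapes lie inside $\Box$. The average of $F_J$ over all $j$-sets is a scalar $q_j$.

Let $\kappa$ be the union of the lines of $\la$ longer than $n^{3/4}$. Then $|\kappa\cap\Box|\le2n^{3/4}\le j/2$, and $n-|\kappa|\le9Bm$ by Lemma \ref{deg}(ii). Take a set $D$ of $n-|\kappa|$ points, and a unit vector $v\in V_\la$ which is $V_\kappa$-isotypic for the symmetric group on the complement of $D$. If $F_Jv\ne0$, then some diagram of size $|J\setminus D|$ lies in both $\kappa$ and $\Box$. Hence $|J\cap D|\ge j/2$. Evaluating $q_j$ at $v$ gives $q_j\le2^j(9Bm/n)^{j/2}$.

For $\eta\le1/4$, a proportion at least $2^{-j}$ of all $j$-sets avoid $A$, and these form a single $H$-orbit. Also $\pi_{A'}\le F_{A'\setminus A}$. Therefore
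\begin{equation}\label{p2}
p_j\le2^jq_j\le(144Bm/n)^{j/2}.
\end{equation}

\smallskip
(iii) Put $c=4320B$. For large $n$ we have $p_j^3\le(cj/n)^j$ for all $1\le j\le m$. This follows from \eqref{p1} alone if $j<4n^{3/4}$, and from \eqref{p1} and \eqref{p2} otherwise.

In the tensor product of nine of our modules, take the tensor product of the subspaces $\pi_AU$. The sum in Lemma \ref{relative}, divided by the dimension of this subspace, is at most
\[
\sum_{j=1}^m\binom mj\binom{n-m}j\Bigl(\frac{cj}n\Bigr)^{3j}\le\sum_{j=1}^m\Bigl(\frac{e^2c^3j}n\Bigr)^j\le\sum_{j\ge1}(e^2c^3\eta)^j.
\]
This is less than $1$ for small $\eta$. Now apply Lemma \ref{relative} to two such products.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Part (ii) follows from (i) and Theorem \ref{gill}, with $K=C/\delta$. Suppose that (i) fails for some $0<\eps<1$. After discarding factors, we obtain a sequence of products $\prod\chi_i$ which do not cover $G$, and whose shapes $\la^i$ form a small family of weight $W=2+\eps$. We pass to subsequences freely.

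\smallskip
(a) Suppose first that the family is diffuse. Fix $t$ with $W(1-1/t)>2$, and put $v=W/12t$ and $w=(t-1)v<1/4$. Split the family into $12t$ subfamilies of weight $v$. Let $Y=\prod_{j\le t}\SSS_{B_j}\le\SSS_{n-2}$, with nearly equal blocks.

Take $t$ of the subfamilies. By Proposition \ref{near}(ii), the tensor product of the $j$th has a $Y$-constituent in which every component except possibly the $j$th is $v$-flat. Multiply these $t$ constituents. By \eqref{fs}, the resulting module for each $\SSS_{B_j}$ satisfies the hypothesis of Lemma \ref{moment} with exponent $w$. So there is a $Y$-constituent with all components $w$-flat.

By (F3) and (F1), the corresponding product of the $\chi_i$ has a constituent with a $w$-flat shape. We obtain twelve such constituents from disjoint sets of factors. As $12w>2$, Proposition \ref{flat} shows that $\prod\chi_i$ covers $G$, a contradiction.

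\smallskip
(b) We may now assume that there is a fixed $0<\gamma\le1/4$ with $\sum b_i\ge\gamma n$, where $L=n^{1-\gamma}$ and $b_i=b(\la^i,L)$. Lemma \ref{deg}(ii) gives $\max b_i=o(n)$. Call $i$ \emph{good} if $\log f^{\la^i}\le(6/\gamma)b_i\log n$. As $W<3$, the $b_i$ with $i$ good have sum at least $\gamma n/2$.

Let $C\ge1$ be as in Theorem \ref{gill}, and put $B=20C/\gamma^2$. Take $\eta,m,\Box,A,H$ as in Lemma \ref{square}, with $38B\eta<\eps/2$. We can choose $38$ disjoint sets $I$ of good indices, each satisfying
\[
3Cm/\gamma\le\sum_{i\in I}b_i\le3Cm/\gamma+o(n).
\]
Each then satisfies $\prod_If^{\la^i}\le n^{Bm}$.

The boxes of $\la^i$ with both coordinates at most $L$ form a subdiagram, which has size $o(n)$ by (F5). At least $n/3$ of the other boxes lie to its right, or at least $n/3$ lie below it. By adding boxes on that side only, we extend it to a diagram $\mu^i\subseteq\la^i$ of size $m$ which is not self-conjugate. Since $b(\mu^i,L)\ge b_i$, Lemma \ref{deg}(ii) gives $\log f^{\mu^i}\ge(\gamma/3)b_i\log n$. By Theorem \ref{gill},
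\begin{equation}\label{local}
\bigotimes_{i\in I}V_{\mu^i}\ \text{ covers }\SSS_m,\quad\text{for each of the sets }I.
\end{equation}

By \eqref{local} and (F1), each $\prod_I\chi_i$ has a constituent of degree at most $n^{Bm}$ with a shape containing $\Box$. So Lemma \ref{square} shows that the product over eighteen of the sets is $\succeq\Ind_H^GX$ for some $X\ne0$.

Now take a nineteenth set $I$. For $i\in I$, choose a constituent $V_{\mu^i}\boxtimes V_{\theta^i}$ of the restriction of $V_{\la^i}$ to $\SSS_A\times\SSS_{n-m}$. It remains irreducible on $H$, because $\mu^i$ is not self-conjugate. It is stable under conjugation by a transposition in $\SSS_A$, so it occurs in $\chi_i|_H$ even when $\chi^{\la^i}$ splits on $G$.

Let $H_0=G_{n-m}$ be the pointwise stabilizer of $A$, so that $H/H_0\cong\SSS_m$. With $\Theta=\bigotimes_IV_{\theta^i}$, \eqref{local} gives
\[
\prod_{i\in I}\chi_i|_H\succeq\C[H/H_0]\otimes\Theta=\Ind_{H_0}^H(\Theta|_{H_0}).
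\]
Thus the product over nineteen of the sets is $\succeq\Ind_{H_0}^GX_1$ for some $X_1\ne0$. In the same way, the other nineteen yield a module $\Ind_{H_0}^GX_2$.

Some element of $G$ interchanges $A$ with a disjoint $m$-set and fixes all other points. Mackey's formula and (F2) therefore give
\[
(\Ind_{H_0}^GX_2)|_{H_0}\succeq\Ind_{G_{n-2m}}^{H_0}(X_2|_{G_{n-2m}})\succeq X_2\otimes\tau^m,
\]
where $\tau$ is now the natural module of $H_0$.

Let $U$ afford the product of the unused $\chi_i$. Their shapes form a small family of weight at least $W-38B\eta>2$. Since $m\sim\eta n$, Proposition \ref{near}(i) and (F1) show that $U|_{H_0}\otimes\tau^m$ covers $H_0$ for large $n$. Hence
\[
\prod_i\chi_i\succeq\Ind_{H_0}^G\bigl(X_1\otimes X_2\otimes\tau^m\otimes U|_{H_0}\bigr)
\]
covers $G$. This contradiction completes the proof.
\end{proof}

\section{McKay graphs: Proofs of Theorem \ref{diam} and Corollary \ref{linear}}\label{pfdiam}

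\begin{proof}[Proof of Theorem \ref{diam}]
Part (i) follows from Theorem \ref{sharp}(ii) by taking all the $\chi_i$ equal to $\alpha$.

For (ii) we adapt the usual double count for separating systems of sets, cf.\ \cite{Ka}. Fix $r\ge2$, and put $h=r^2$, $k=h^2$ and $\Box=(h^h)$. For large $n$, the character $\alpha=\chi^{(n-k,h^h)}|_G$ is irreducible of degree $n^{k+o(1)}$, and it occurs in the restriction of $U=V_{(n-k)}\circ V_\Box$. Let $\nu\vdash n$ have $r$ rows, with lengths as equal as possible.

Suppose that $\MC(G,\alpha)$ has a path of length $l$ from $1_G$ to $\chi^\nu|_G$. Then $U^{\otimes l}$ contains $V_\mu$ for some $\mu\in\{\nu,\nu'\}$. By Mackey's formula, $V_\mu$ occurs in a summand induced from the common stabilizer of certain $k$-sets $A_1,\dots,A_l$. Let $Z$ be the set of points lying in none of these sets, and let $B_i$ be the set of points lying in $A_i$ only.

On the inducing module, $\SSS_Z$ acts trivially, and $\SSS_{B_i}$ acts with shapes contained in $\Box$. Frobenius reciprocity gives
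\[
|Z|\le\mu_1\le\lceil n/r\rceil,\qquad|B_i|\le|\mu\cap\Box|\le rh=k/r.
\]
Every other point lies in at least two of the sets, so $lk\ge2(n-\lceil n/r\rceil)-lk/r$. Since $\log|G|/\log\alpha(1)\sim n/k$, we conclude that
\[
l\ge\Bigl(\frac{2(r-1)}{r+1}-o(1)\Bigr)\frac{\log|G|}{\log\alpha(1)}.
\]
Taking $r$ large proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
By \cite{Ra}, for large $N$ every partition of $N$ has degree at least $N(N-1)(N-5)/6$, apart from $(N)$, $(N-1,1)$, $(N-2,2)$, $(N-2,1^2)$ and their conjugates.

We first show that there is $N_0$ such that, for $N\ge N_0$, any product of $N-2$ irreducible characters of degree greater than $N-1$ covers $G_N$. By Murnaghan's tables \cite{Mu}, the squares of $\chi^{(N-2,2)}$ and $\chi^{(N-2,1^2)}$ contain every $\chi^\mu$ with $\mu_1\ge N-3$, and so are $\succeq\tau^3$. If at least $0.9N$ of the factors have these shapes or their conjugates, then pairing equal factors shows that the product is $\succeq\tau^{N-1}$, which covers $G_N$.

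Otherwise the product of the degrees is at least $N^{(2.1-o(1))N}$, even after any bounded number of factors is deleted. Take $\delta$ from Theorem \ref{sharp} with $\eps=1/20$. If at least $C/\delta$ factors have degree greater than $|G_N|^\delta$, apply Theorem \ref{gill}. If not, delete those factors and apply Theorem \ref{sharp}(i).

Now take $n-1$ non-linear irreducible characters of $G$, and suppose that exactly $a$ of them have degree $n-1$. If $a\le1$, we are done by the above. If $a\ge2$, then up to a linear character the product of these $a$ factors is $\succeq\tau^a\succeq\Ind_{G_N}^G1$, where $N=n-a$. By (F1), it is enough to show that the product of the modules $V_\la$ belonging to the other $N-1$ factors covers $\SSS_N$.

Each such $\la$ contains $(2,2)$ or $(3,1,1)$. So if $N\ge N_0$, each $V_\la|_{\SSS_N}$ has a constituent of degree greater than $N-1$, and the first part of the proof applies. If $N<N_0$ and $n$ is large, then $\la$ or $\la'$ contains $(N,1)$. Hence $V_\la|_{\SSS_N}\succeq\tau$ up to a sign twist, and $\tau^{N-1}$ covers $\SSS_N$.
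\end{proof}

\end{document}
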